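# Decomposing random hypergraphs into copies of an arbitrary hypergraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an $r$-uniform hypergraph with $r$-density $m_r(H)>1$. In the binomial random $r$-graph, the numbers of copies of $H$ through the individual edges become concentrated slightly above $p=n^{-1/m_r(H)}$. We show that, up to a power of $\log n$, the same edge probability suffices for an exact $H$-decomposition, subject only to divisibility. No balancedness or regularity assumption on $H$ is needed. For every graph $H$ containing a cycle, this determines the $H$-packing number of the random graph exactly. The proof uses neither absorbers nor the nibble: it derives a differential inequality in $p$ from uniform estimates for extension counts.

## 1 Introduction

Partitioning the edges of a graph or hypergraph into copies of a fixed $H$ is the basic problem of design theory. For large complete hosts the obvious divisibility conditions are sufficient, by theorems of Wilson [21], Keevash [13], and Glock, Kühn, Lo and Osthus [8]. Sparse hosts are much less well understood.

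Here the host is the binomial random $r$-graph $\mathbb G_{n,p}$. The relevant local quantities are *extension counts*, such as the number of copies of $H$ through a given edge. Spencer [19] showed when these counts are asymptotically equal for all roots, and Šileikis and Warnke [18] proved that his condition is qualitatively necessary in the strictly balanced grounded case. Once the counts are concentrated, the nibble method covers almost all edges. Exact results have required polynomially larger $p$, because they rely on absorbers that are denser than $H$.

We prove that, for every $H$ with $m_r(H)>1$, this polynomial gap is not real.

### 1.1 Main result

We identify an $r$-graph with its edge set. For a set $S$ of edges, $V(S)$ is their union and $v_S:=|V(S)|$. We write $\deg_G(I)$ for the number of edges of $G$ containing the vertex set $I$. Throughout, $r\ge2$ and $H$ is a fixed $r$-graph with $h\ge 2$ edges and $v$ vertices, none of them isolated. Set
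$$
m_r(H):=\max_{S\subseteq H,\ |S|\ge2}\frac{|S|-1}{v_S-r},\qquad d_i:=\gcd\{\deg_H(I):|I|=i\}\quad(0\le i\le r).
$$
An *$H$-packing* of $G$ is a family of edge-disjoint copies of $H$ in $G$, and the uncovered edges form its *leave*. It is an *$H$-decomposition* if the leave is empty. This requires $G$ to be *divisible*, meaning that $d_{|I|}$ divides $\deg_G(I)$ whenever $|I|<r$.

**Theorem 1** (Main result: exact decompositions). *Let $H$ be an $r$-graph with $m_r(H)>1$. There is a constant $C>0$ such that, for all $p=p(n)$ with*
$$
n^{-1/m_r(H)}(\log n)^C\le p\le 1/2, \tag{1}
$$
*we have*
$$
\lim_{n\to\infty}\mathbb P\bigl(\mathbb G_{n,p}\text{ has an $H$-decomposition}\ \big|\ \mathbb G_{n,p}\text{ is divisible}\bigr)=1.
$$

For graphs, the assumption $m_2(H)>1$ just says that $H$ contains a cycle.

### 1.2 Further results: packings without conditioning

The unconditioned random graph is usually not divisible. Our next result says that with high probability (whp) it attains the trivial degree bound on the size of a packing. For complete graphs this bound was studied by Caro and Yuster [3].

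**Theorem 2** (Graphs: exact packing number). *Let $H$ be a graph containing a cycle, and let $d:=d_1$. If (1) holds with $C$ large enough, then whp the largest $H$-packing of $\mathbb G_{n,p}$ consists of exactly*
$$
\Bigl\lfloor \frac{d}{2h}\sum_{x\in[n]}\Bigl\lfloor\frac{\deg(x)}{d}\Bigr\rfloor\Bigr\rfloor
$$
*copies of $H$.*

For hypergraphs we bound the order of the leave. Part (ii) below shows that the exponent in (1) cannot be improved for these packing results.

**Theorem 3** (Hypergraphs: small leave). *Let $H$ be an $r$-graph with $m_r(H)>1$, and let $j\le r-1$ be the largest index with $d_j>1$.*

*(i) If (1) holds with $C$ large enough, then whp $\mathbb G_{n,p}$ has an $H$-packing whose leave has $O(n^j)$ edges.*

*(ii) If $n^{-r}\ll p\ll n^{-1/m_r(H)}$, then whp every $H$-packing covers only a $o(1)$ proportion of the edges.*

### 1.3 Discussion: earlier work and the method

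Yuster [23] conjectured that $\mathbb G_{n,p}$ has a triangle packing with leave at most $3n$ once $p\ge(1+\varepsilon)\sqrt{(\log n)/n}$, and asked the analogous question for $K_q$. The closest earlier result is due to Delcourt, Kelly and Postle [5]. They obtained a linear leave for $p\ge n^{-1/3+\varepsilon}$ when $q=3$, and for $p\ge n^{-1/(q+0.5)+\varepsilon}$ when $q\ge4$. They also identified the density of absorbers as the bottleneck. Theorem 2 gives the predicted exponent $2/(q+1)$ as a special case, though not the conjectured logarithmic factor.

For general $H$, the results of [8] require constant density, and those of Keevash [14] require density $n^{-\alpha}$ for a small $\alpha>0$. For recent work on *fractional* clique decompositions of random graphs and hypergraphs, see [11, 17, 20].

Our proof rests on a simple observation: adding an edge-disjoint copy of $H$ never makes a packing problem worse. We use it twice.

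* **Monotonicity.** If a function never decreases when a copy of $H$ is added, then its expectation essentially increases with $p$. In particular, a sparse leave remains available as $p$ grows.
* **Planting.** Suppose the leave contains many small pieces, each of which could be covered by planting a few new edges. Such a planting can be simulated by adding *and removing* copies of $H$. Comparing the two operations shows that a suitable free energy decays rapidly in $p$, so the pieces disappear without any planting.

Following the logarithm of a partition function while the density changes is in the spirit of Johansson, Kahn and Vu [10]. The comparison is a canonical path argument, as in [7]. Its congestion is controlled by extension counts.

### 1.4 Organization of the paper

Section 2 collects preliminaries, whose routine proofs are in the appendices. Section 3 states the monotonicity and planting results and deduces Theorem 1. Section 4 proves the comparison inequalities, which Sections 5 and 6 use to establish those two results. Section 7 proves Theorems 2 and 3, and Section 8 has some concluding remarks.

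## 2 Preliminaries

Fix a rational $m>1$ with $m\ge m_r(H)$. Theorems 1–3 concern $m=m_r(H)$. Put
$$
p_0:=n^{-1/m}(\log n)^{C_0},\qquad \delta:=(\log n)^{-4},\qquad a:=2r+6,\qquad k:=d_0d_1\cdots d_{r-1},
$$
where $C_0$ is a large constant. We always assume that $n$ is large and $p_0\le p\le1/2$. Implicit constants depend only on $H$ and $m$.

### 2.1 Divisibility classes

Degrees extend linearly to integer vectors $M$ indexed by $r$-sets. The *class* of $M$ is
$$[M]:=(\deg_M(I)\bmod d_{|I|})_{|I|<r}.$$
Thus $M$ is divisible exactly when $[M]=0$, and $k[M]=0$ always holds. The classes on $[n]$ form an abelian group $\Gamma$ with $\log|\Gamma|=O(n^j)$, where $j\le r-1$ is as in Theorem 3.

For a character $\gamma$ of $\Gamma$, let $|\gamma|$ be the number of $r$-sets $f$ with $\gamma([f])\ne1$. The next lemma is proved in Appendix A.

**Lemma 4.** *For every constant $c>0$ we have $\sum_{\gamma\neq1}e^{-cp|\gamma|}\le \exp(-n^{\Omega(1)})$.*

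Fix $\rho\in\Gamma$, and let $\pi=\pi_p$ be the law of $\mathbb G_{n,p}$ conditioned on having class $\rho$. All estimates will be uniform in $\rho$. We have
$$
\mathbf 1_{\{[G]=\rho\}}=\frac1{|\Gamma|}\sum_\gamma\overline{\gamma(\rho)}\prod_{f\in G}\gamma([f]), \tag{2}
$$
and $|1-p+p\zeta|\le e^{-\Omega(p)}$ for every $k$-th root of unity $\zeta\ne1$. By Lemma 4, every class therefore has probability $(1+o(1))/|\Gamma|$. For the same reason,
$$
|\mathbb E_\pi Y-\mathbb E\, Y(\mathbb G_{n,p})|\le\exp(-n^{\Omega(1)}) \tag{3}
$$
whenever $|Y|\le1$ and $Y$ depends on at most $(\log n)^2$ of the $r$-sets.

We also need a rooted form of the signed decomposition theorems of Graver and Jurkat [9] and Wilson [22]. It is proved in Appendix B.

**Lemma 5.** *Let $R,W$ be disjoint sets with $|W|\ge v+r$. Every divisible vector $M$ on $R\cup W$ is an integer combination of copies $Y$ of $H$ in $R\cup W$, each of which satisfies $V(Y)\cap R\subseteq f$ for some $f$ with $M(f)\ne0$.*

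### 2.2 Extension counts

Call an $r$-graph $X$ *sparse over* a vertex set $R$ if $|S|\le m|V(S)\setminus R|$ for all $S\subseteq X$. The following facts are immediate from the definitions.

* If $m_r(X)\le m$, then $X-e$ is sparse over $e$ for every $e\in X$.
* If $X$ is sparse over $R$ and $X'$ is sparse over $R\cup V(X)$, then $X\cup X'$ is sparse over $R$.
* Gluing two $r$-graphs with $m_r\le m$ along one edge gives an $r$-graph with $m_r\le m$.

Our arguments involve finitely many auxiliary $r$-graphs, which depend only on $H$ and $m$. Let $N_0$ bound their numbers of vertices. The constant $C_0$ is chosen after $N_0$. We call $G$ *typical* (for $p$) if the following hold.

**(T1)** Whenever $X$ is an $r$-graph on a set $U$ with $|U|\le N_0$ and $X$ is sparse over $R\subseteq U$, every injection $R\to[n]$ has $(1\pm\delta)n^{|U\setminus R|}p^{|X|}$ extensions to an injection $\varphi:U\to[n]$ with $\varphi(X)\subseteq G$.

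**(T2)** For every set of at most $N_0$ vertices, at least $2^{-N_0^r}n$ other vertices form no edge of $G$ with any $r-1$ of them.

**Lemma 6.** *We have $\pi(G\text{ is not typical})=n^{-\omega(1)}$.*

This follows from polynomial concentration and (3); see Appendix A.

### 2.3 Anti-edges and fake edges

We borrow two gadgets from refined absorption [5, 6]. Fix an edge of $H$. To *attach* a copy of $H$ to an $r$-set $f$ means to identify this edge with $f$, all other vertices of the copy being new.

* An *anti-edge* on $f$ is $T-f$, where $T$ is a copy of $H$ attached to $f$.
* A *fake edge* on $f$ is a union of anti-edges, one on each $g\in K-f$, where $K$ is a copy of $H$ attached to $f$. The edges of $K$ are not included.

Both gadgets are sparse over $f$ and have $m_r\le m$. Their classes are $-[f]$ and $[f]$, respectively. A fake edge has at most $h^2$ edges.

## 3 Exact decompositions (Theorem 1)

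Theorem 1 is the case $\rho=0$, $\ell=0$ of the following statement, which will also give Theorems 2 and 3(i).

**Theorem 7.** *Suppose that, with $\pi_{p_0}$-probability at least $1-n^{-a}$, the $r$-graph $G$ can be made divisible by deleting at most $\ell$ edges. If $p_0(\log n)^{r+6}\le p\le1/2$, then with $\pi_p$-probability $1-O(n^{-2})$ there is an $H$-packing of $G$ whose leave has at most $\ell$ edges.*

The plan is to start at density $p_0$ with the empty packing. As the density grows, we first convert the uncovered edges into divisible pieces of bounded size, and then eliminate these pieces.

### 3.1 The two key propositions

Let $u$ be a real function on the $r$-graphs of class $\rho$, with maximum norm $\|u\|$. For a divisible $X$, set
$$\nabla_Xu(G):=\begin{cases}u(G\cup X)-u(G)&\text{if }X\cap G=\emptyset,\\ 0&\text{otherwise.}\end{cases}$$
Call $u$ *$H$-increasing* if $\nabla_Tu\ge0$ for every copy $T$ of $H$. Define
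$$
\mathcal D(u):=\mathbb E|\nabla_Tu(G)|,
$$
where $G\sim\pi_p$ and $T$ is an independent, uniformly random copy of $H$ on $[n]$.

**Proposition 8** (Monotonicity). *There is $c>0$ such that every $H$-increasing $u$ satisfies*
$$
\frac{d}{dp}\mathbb E_{\pi_p}u\ \ge\ c\,n^r\mathcal D(u)-n^{-a}\|u\|.
$$
*In particular, increasing $p$ lowers the probability of an $H$-increasing event by at most $n^{-a}$.*

A *job type* consists of a nonempty divisible multi-$r$-graph $A$, its vertex set $R$, and an $r$-graph $X$ of one of two kinds:

* **(a)** $X$ consists of one fake edge on each edge of $A$, counted with multiplicity;
* **(b)** $A$ is simple, and $X$ consists of one anti-edge on each edge of $A$.

In both cases $X$ is divisible. A *job* $J$ of this type is an injection $R\to[n]$, and $A_J$ denotes the image of $A$. A *placement* of $J$ is an extension of $J$ to an injection $\varphi$ on $R\cup V(X)$. A *list* $\xi$ is a multiset of jobs. It has *load* at most $\theta$ if
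$$\sum_{J\in\xi}\deg_{A_J}(I)\le\theta n\qquad\text{for all $(r-1)$-sets } I.$$
In that case each set $I$ with $|I|<r$ lies in an edge of $A_J$ for at most $\theta n^{r-|I|}$ jobs $J\in\xi$.

**Proposition 9** (Planting). *Fix finitely many job types, all of the same kind. Let $p_0\le q\le1/4$ and $\theta\le q(\log n)^{-5}$. Suppose that, for each $G$ of class $\rho$, certain lists of load at most $\theta$ are declared valid, and that the following hold whenever $\xi$ is valid for $G$.*

**(P1)** *$\xi$ is valid for $G\cup T$, for every copy $T$ of $H$ that is edge-disjoint from $G$.*

**(P2)** *Let $J\in\xi$. For all but an $O(1/\log n)$ proportion of its placements $\varphi$, either $\varphi(X)$ shares an edge with $G$, or $\xi-J$ is valid for $G\cup\varphi(X)$.*

**(P3)** *For kind (b), the $A_J$ with $J\in\xi$ are edge-disjoint subgraphs of $G$.*

*If $\pi_q(\text{no list is valid})\le\varepsilon$, then*
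$$\pi_{2q}(\text{the empty list is not valid})\le n^{r+2}(\varepsilon+n^{-a}).$$

The initial list is supplied by the next lemma, which we prove in Section 3.3.

**Lemma 10.** *There is a constant $N_1$ with the following property. If $G$ is typical for $p_0$, then every divisible vector supported on $G$ is congruent modulo $k$ to a sum $\sum_iA_i$ of divisible multi-$r$-graphs. Each $A_i$ has at most $N_1$ vertices and multiplicities below $k$, and every $(r-1)$-set has degree $O(np_0\log n)$ in $\sum_iA_i$.*

### 3.2 Proof of Theorem 7

Let $\theta_1:=C_1p_0\log n$ for a large constant $C_1$, and let $\theta:=\theta_1(\log n)^{r-1}$. Then $\theta\le(p/4)(\log n)^{-5}$.

*First round.* A *token* on an $r$-set $f$ is either the edge $f$ itself or a fake edge on $f$. We use all job types of kind (a) in which $A$ has at most $N_1$ vertices and multiplicities below $k$. Declare $\xi$ valid for $G$ if $G$ is an edge-disjoint union of at most $\ell$ edges, some copies of $H$, and some tokens, such that:

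1. for every $r$-set $f$, the number of tokens on $f$ plus $\sum_{J\in\xi}A_J(f)$ is a multiple of $k$;
2. writing $L$ for the union of the tokens, every set $I$ with $|I|<r$ satisfies
$$
D(I):=\deg_L(I)+h^2\sum_{J\in\xi}\deg_{A_J}(I)\le\theta_1(\log n)^{|I|}n^{r-|I|}. \tag{4}
$$

Valid lists have load at most $\theta$, and (P1) is clear. To check (P2), regard the planted fake edges as new tokens. This preserves condition 1.

Each edge of a fake edge on $f$ meets $R$ in a subset of $f$. Hence $D(I)$ does not increase when $I\subseteq\varphi(R)$. The only other affected sets are the images of $O(1)$ sets $I'\not\subseteq R$, and for these $D$ increases by $O(1)$. Put $i=|I'|$ and $i_0=|I'\cap R|<i$. For a random placement, the old values satisfy
$$
\mathbb E_\varphi D(\varphi(I'))=O\bigl(D(\varphi(I'\cap R))\,n^{i_0-i}\bigr)=O\bigl(\theta_1(\log n)^{i_0}n^{r-i}\bigr).
$$
By Markov's inequality, $D(\varphi(I'))$ exceeds half of its bound in (4) with probability $O(1/\log n)$. This proves (P2).

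Now let $G$ be typical for $p_0$, and let $L\subseteq G$ be divisible with $|G\setminus L|\le\ell$. Take the edges of $L$ as tokens and apply Lemma 10 to $-L$. This gives a valid list when $C_1$ is large. By Lemma 6 and Proposition 8, some list is therefore valid with $\pi_{p/4}$-probability $1-O(n^{-a})$. By Proposition 9, the empty list is valid with $\pi_{p/2}$-probability $1-O(n^{r+2-a})$.

*Second round.* We use all job types of kind (b) with $|A|\le kh^2$. Declare a list $\xi$ of load at most $\theta$ valid if $G$ is an edge-disjoint union of at most $\ell$ edges, some copies of $H$, and the $A_J$ with $J\in\xi$. Properties (P1) and (P3) are clear. So is (P2), because an edge together with an anti-edge on it is a copy of $H$.

Suppose the empty list was valid in the first round. Then the tokens on each $r$-set split into groups of $k$. Each group is divisible and has at most $kh^2$ edges, so by (4) these groups form a valid list for the second round. Proposition 9 now shows that the empty list is valid with $\pi_p$-probability $1-O(n^{2r+4-a})=1-O(n^{-2})$. This is the required packing. ∎

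### 3.3 Deferred proof of Lemma 10

Coning from one bounded vertex set gives small generators, but with a large load. We spread the load by choosing the cone independently for every edge. The analysis is the correlation gap argument for submodular functions (see [1]).

*Proof of Lemma 10.* Let $\Lambda\le\mathbb Z_k^G$ be the group of divisible vectors. Set $\sigma(g):=g$ for $g\in G$. For an $r$-set $g\notin G$, let $\sigma(g)$ be a uniformly random labelled fake edge on $g$ inside $G$, which exists by (T1). Extend $\sigma$ linearly, and note that it preserves classes.

Let $W\subseteq[n]$ be an independent, uniformly random set of size $v+r$. For $f\in G$, let $\Lambda_f\le\Lambda$ be generated by the vectors $\sigma(Y)$, where $Y$ runs over the copies of $H$ on $f\cup W$. These vectors are supported on
$$X_f:=\bigcup_{g\subseteq f\cup W}\sigma(g),$$
which has a bounded number of vertices. Lemma 5 with $R=[n]\setminus W$ shows that, for every outcome,
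$$
\sum_{f\in G}\Lambda_f=\Lambda. \tag{5}
$$

By (T1), the expected number of $f\in G$ with $g\subseteq f\cup W$ is $\mathbf 1_{\{g\in G\}}+O(p_0)$. Now apply (T1) to a fake edge, rooted first at its $r$-set and then at each of its edges. This gives $\sum_{g\notin G}\mathbb P(e\in\sigma(g))=O(1/p_0)$ for every $e\in G$. Consequently
$$
\sum_{f\in G}\mathbb P(e\in X_f)=O(1)\qquad(e\in G). \tag{6}
$$

In one *round*, sample a copy of $(\Lambda_f,X_f)$ independently for each $f$. Let $\Lambda'$ and $\Lambda''$ be the sums of all groups sampled before and after the round. Add the new groups in a fixed order, and let $(\Lambda_f^*)$ be an independent copy of the correlated family in (5).

In expectation, adding $\Lambda_f$ increases the logarithmic size by as much as adding $\Lambda_f^*$ would. The increase caused by a given subgroup can only shrink when the starting group grows. So the latter increase is at least that caused by adding $\Lambda_f^*$ to $\Lambda''+\sum_{f'<f}\Lambda^*_{f'}$. Summing over $f$ and using (5), we get
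$$
\mathbb E\log|\Lambda''/\Lambda'|\ \ge\ \mathbb E\log|\Lambda/\Lambda''|.
$$
Each round therefore at least halves the expected logarithm of the index.

After $\lceil(r+1)\log_2n\rceil$ rounds the sampled groups whp generate $\Lambda$. By (6) and the Chernoff bound, whp every edge lies in $O(\log n)$ sampled sets $X_f$. Since all $(r-1)$-degrees of $G$ are at most $2np_0$, the lemma follows. ∎

## 4 Comparison inequalities

In this section we bound the effect of planting a divisible $r$-graph in terms of $\mathcal D$. A signed decomposition into copies of $H$ is usually too dense to occur in $\mathbb G_{n,p}$. We therefore represent its edges by anti-edges, so that all intermediate $r$-graphs stay sparse.

### 4.1 Routes

Besides the job types (a) and (b), we consider the unrooted case

* **(c)** $R=\emptyset$, and $X$ is divisible with $m_r(X)\le m$.

A *route* is a sequence of $r$-graphs on a finite set $U\supseteq R$ that starts at $X$ and ends at $\emptyset$. Any two consecutive terms must be $Z$ and $Z\cup T$, in some order, where $T$ is a copy of $H$ edge-disjoint from $Z$. We call $(Z,T)$ a *step*.

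**Lemma 11.** *In each of the cases (a)–(c) there is a route with no edge inside $R$. In case (c), its only edges inside $V(X)$ are those of $X$. For each step there are a set $V_1\supseteq V(T)$ and a subgraph $Z_1\subseteq Z$ on $V_1$ that is sparse over $V(T)$, such that one of the following holds.*

* *Plain step: $Z_2:=Z\setminus Z_1$ is sparse over $V_1\cup R$. The set $V_1\cap R$ is empty or a proper subset of an edge of $A$.*
* *Special step (case (b) only): there is $f\in A$ with the following property, where $H_f$ denotes $f$ together with its anti-edge in $X$. The set $b:=V_1\cap(R\cup V(H_f))$ is an edge of $H_f-f$. Moreover, $Z\setminus Z_1$ splits into $Z_*\subseteq H_f\setminus\{f,b\}$ and a part $Z_2$ that is sparse over $V_1\cup V(H_f)\cup R$.*

*Proof.* We use two moves.

*Move 1* replaces an edge $b$ by a fake edge. Take a copy $K$ of $H$ attached to $b$. For each $g\in K-b$ in turn, add a copy of $H$ attached to $g$. Then remove $K$.

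*Move 2* creates an anti-edge on every edge of a copy $Y$ of $H$ whose edges are absent. For each $g\in Y$ in turn, add a copy of $H$ attached to $g$. Then remove $Y$. Run backwards, this move deletes one anti-edge from each edge of $Y$.

In cases (b) and (c), first apply Move 1 to every edge of $X$. In case (b) the resulting steps are special, with $V_1=V(K)\cup V(T)$ and $Z_1=Z\cap K$. Here $Z_*$ consists of the remaining edges of $H_f-f$ other than $b$. In case (c) the steps are plain, with $V_1=V(X)\cup V(K)\cup V(T)$ and $Z_1=Z\cap(X\cup K)$. In both cases $Z_2$ is built from subgraphs of anti-edges, each with its own new vertices, so it is sparse as required.

In all three cases we now have a union of anti-edges, one on each edge of a divisible $r$-graph $A'$. Put $R':=R$ in cases (a) and (b), and $R':=V(X)$ in case (c). Every edge of $A'$ meets $R'$ in a proper subset of an edge of $A$, or of $X$ in case (c).

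Apply Lemma 5 with $R'$ in place of $R$, taking for $W$ the set $V(A')\setminus R'$ together with $v+r$ new vertices. This gives an identity
$$A'+\sum_i Y_i^-=\sum_i Y_i^+.$$
Run Move 2 forwards for each $Y_i^-$, and then backwards for each $Y_i^+$. This ends at $\emptyset$. Every edge of an anti-edge contains one of that anti-edge's new vertices, so no multiple edges arise. These steps are plain, with $V_1=V(Y)\cup V(T)$ and $Z_1=Z\cap Y$. ∎

### 4.2 Congestion

Fix a route for each case that we use. From now on, placements are injections of the whole set $U$. We write $\mathbb E_\varphi$ for the average over placements, and set
$$\mathcal E(u):=\mathbb E\bigl[\mathbf 1_{\{G\text{ not typical}\}}|\nabla_Tu(G)|\bigr].$$

**Lemma 12.** *(i) In case (c), every function $u$ satisfies*
$$\mathbb E_\pi\mathbb E_\varphi|\nabla_{\varphi(X)}u(G)|\le O(\mathcal D(u))+n^{-\omega(1)}\|u\|.$$

*(ii) Let $\xi$ be a list of load at most $\theta$, and let $\mathcal G$ be a set of typical $r$-graphs of class $\rho$. For kind (b), assume that the $A_J$ are edge-disjoint subgraphs of every $G\in\mathcal G$. Then, for each $G\in\mathcal G$ and $J\in\xi$, one can declare an $\Omega(1)$ proportion of the placements admissible so that the following holds. Admissible placements satisfy $\varphi(X)\cap G=\emptyset$, and every function $u$ satisfies*
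$$
\sum_{G\in\mathcal G}\pi(G)\sum_{J\in\xi}\mathbb E_\varphi\bigl[\mathbf 1_{\{\varphi\text{ admissible}\}}|\nabla_{\varphi(X)}u(G)|\bigr]\le O\bigl(n^r(\theta\log n+\delta p)\bigr)\mathcal D(u)+n^{O(1)}\mathcal E(u).
$$

*Proof.* Call $\varphi$ *free* for $G$ if it maps no edge of the route into $G$. Let $G$ be typical. By (T2), an $\Omega(1)$ proportion of the extensions of any injection of $R$ are free. In case (c) the same holds for any injection of $V(X)$ that maps no edge of $X$ into $G$. For free $\varphi$, the triangle inequality gives
$$
|\nabla_{\varphi(X)}u(G)|\le\sum_{\text{steps }(Z,T)}|\nabla_{\varphi(T)}u(G\cup\varphi(Z))|.
$$

We treat each step separately, substituting $G':=G\cup\varphi(Z)$ and $\psi:=\varphi|_{V(T)}$. The pair $(G',\varphi)$ determines $G$, and $\pi(G)\le p^{-|Z|}\pi(G')$. Those $G'$ that are not typical contribute at most $n^{O(1)}\mathcal E(u)$. It remains to count the preimages of a pair $(G',\psi)$ with $G'$ typical.

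(i) Here $Z$ is sparse over $V(T)$, so (T1) allows at most $2n^{|U|-v}p^{|Z|}$ choices of $\varphi$. The step thus contributes $O(\mathcal D(u))$. Lemma 6 handles the terms in which $G$ or $G'$ is not typical.

(ii) We may treat each job type separately. It suffices to define admissibility so that each $(G',\psi)$ has
$$
O\bigl(n^r(\theta\log n+\delta p)\bigr)\cdot n^{|U\setminus R|-v}p^{|Z|} \tag{7}
$$
admissible preimages $(G,J,\varphi)$.

*Plain steps.* Let $i:=|V_1\cap R|$. By (T1) there are at most $2n^{|V_1|-v}p^{|Z_1|}$ choices for $\varphi|_{V_1}$. By the load assumption there are then at most $\theta n^{r-i}$ choices for $J$. Finally, there are at most $2n^{|U\setminus R|-|V_1|+i}p^{|Z_2|}$ choices for the rest of $\varphi$. The product is within (7).

*Special steps.* For an injection $\beta:b\to[n]$, let $\lambda(G,\beta)$ count the pairs $(J,\eta)$ in which $J\in\xi$ and $\eta:V(H_f)\to[n]$ is an injection with
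$$\eta|_f=J|_f,\qquad \eta|_b=\beta,\qquad \eta(Z_*)\subseteq G.$$
Put $\mu:=n^{v-r}p^{|Z_*|}$, and call $\beta$ *overloaded* in $G$ if $\lambda(G,\beta)>\theta\mu\log n$. Declare $\varphi$ admissible if it is free and $\varphi|_b$ is not overloaded for any special step.

Let $i:=|b\cap R|<r$. By the load assumption and (T1), the sum of $\lambda(G,\beta)$ over all $\beta$ with prescribed values on $b\cap R$ is at most $\theta n^{r-i}\cdot2\mu$. So only an $O(1/\log n)$ proportion of the placements of a job are overloaded, and an $\Omega(1)$ proportion are admissible.

Suppose that $(G',\psi)$ has an admissible preimage $(G,J,\varphi)$ with $\varphi|_b=\beta$. We claim that
$$
\lambda(G',\beta)\le(\theta\log n+2\delta p)\mu. \tag{8}
$$
Since the $A_J$ are edge-disjoint subgraphs of $G$, each pair counted by $\lambda(G',\beta)$ is determined by its map $\eta$, and satisfies $\eta(f)\in G$. Consider a pair counted for $G'$ but not for $G$. Its map $\eta$ extends $\beta$ and embeds $Z_*\cup\{f\}$ in $G'$ but not in $G$. This $r$-graph is sparse over $b$, and $G\subseteq G'$ are both typical. By (T1) there are at most $2\delta p\mu$ such maps. Since $\beta$ is not overloaded in $G$, (8) follows.

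To count preimages, first choose $\varphi|_{V_1}$ in at most $2n^{|V_1|-v}p^{|Z_1|}$ ways. This fixes $\beta$. Next choose $(J,\varphi|_{V(H_f)})$ using (8). As
$$|V_1\cup V(H_f)\cup R|=|V_1|+v-2r+|R|,$$
there remain at most $2n^{|U\setminus R|-|V_1|-v+2r}p^{|Z_2|}$ choices for the rest of $\varphi$. The product is again within (7). ∎

## 5 Monotonicity (Proposition 8)

Adding a random copy of $H$ is not quite the same as increasing $p$, since it also biases small subgraph counts. We express this bias through Fourier coefficients of $u$, and show that each of them is much smaller than $\mathcal D(u)$.

Put $y_f:=\mathbf 1_{\{f\in G\}}/p-1$ and $x:=p/(1-p)\le1$. For an $r$-graph $F$, define
$$
\hat u(F):=\mathbb E_\pi\Bigl[u(G)\,\mathbb E_\varphi\prod_{f\in F}y_{\varphi(f)}\Bigr],
$$
where $\varphi$ is a uniformly random injection into $[n]$. Write $\hat u_1$ for the value at a single edge. The derivative of $\mathbb E_\pi u$ equals $\operatorname{Cov}_\pi(u,|G|)/(p(1-p))$, so (3) gives
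$$
\frac d{dp}\mathbb E_\pi u=\binom nr\frac{\hat u_1}{1-p}\pm n^{-\omega(1)}\|u\|. \tag{9}
$$

Glue a divisible $r$-graph $B$ to $F$ along an edge $e$, and let $Y_\varphi:=\prod_{f\in F-e}y_{\varphi(f)}$. Note that
$$1+y_f=\frac{\mathbf 1_{\{f\in G\}}}{p},\qquad 1-xy_f=\frac{\mathbf 1_{\{f\notin G\}}}{1-p}.$$
Adding $\varphi(B)$ to an $r$-graph disjoint from it preserves both the class and $Y_\varphi$, and multiplies $\pi$ by $x^{|B|}$. Expanding $\prod_{f\in\varphi(B)}(1+y_f)-\prod_{f\in\varphi(B)}(1-xy_f)$ therefore gives the exact identity
$$
\sum_{\emptyset\ne S\subseteq B}\bigl(1-(-x)^{|S|}\bigr)\,\hat u\bigl((F-e)\cup S\bigr)=(1-p)^{-|B|}\,\mathbb E_\pi\mathbb E_\varphi\bigl[Y_\varphi\nabla_{\varphi(B)}u(G)\bigr]. \tag{10}
$$

**Claim 13.** *Every $F\subseteq H$ with $|F|\ge2$ satisfies*
$$
|\hat u(F)|=O\bigl(\delta\mathcal D(u)+n^{-a-r-1}\|u\|\bigr). \tag{11}
$$

*Proof of Proposition 8.* Apply (10) with $F=\{e\}$ and $B=H$. Since $u$ is $H$-increasing, the right-hand side is at least $\mathcal D(u)$. By Claim 13, the left-hand side equals $h(1+x)\hat u_1$ up to an error of the size in (11). As $\delta\to0$, the result follows from (9). ∎

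*Proof of Claim 13.* Let $B$ consist of an edge $e$ and $k-1$ fake edges on $e$. Then $B$ is divisible and $m_r(B)\le m$. We use (10) recursively, to express $\hat u(F)$ through coefficients of $r$-graphs with more and more copies.

Let $F$ be any $r$-graph with $|F|\ge2$ and $m_r(F)\le m$, glued to $B$ along an edge $e$. Then $F-e$ is nonempty and sparse over $V(B)$. Expanding $Y_\varphi$ and applying (T1) shows that its average, given $\varphi|_{V(B)}$, is $O(\delta)$ for typical $G$. By Lemmas 6 and 12(i), the right-hand side of (10) thus obeys the bound in (11).

Define $s(F):=v_F-|F|/m$. In $\mathbb G_{n,p}$, the variable $\mathbb E_\varphi\prod_{f\in F}y_{\varphi(f)}$ has second moment $O(n^{-v_F}p^{-|F|})=O(n^{-s(F)})$. By (3) and the Cauchy–Schwarz inequality, (11) therefore holds as soon as
$$s(F)\ge2(a+r+1).$$

It remains to show that the recursion reaches this range. Let $I:=e\cap V(F-e)$ and $F':=(F-e)\cup S$. Then $|F'|\ge2$ and $m_r(F')\le m$, and
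$$
s(F')-s(F)=\Bigl(v_S-r-\frac{|S|-1}m\Bigr)+|I\setminus V(S)|\ \ge\ 0.
$$
Equality forces $I\subseteq V(S)$ and one of two cases.

* $S$ is a single edge. Then $F'\cong F$. These terms, which include $S=\{e\}$, have total coefficient at least $1$ in (10).
* $S$ is *tight*, meaning that $|S|\ge2$ and $|S|-1=m(v_S-r)$.

We need two facts about tight sets. First, a tight $S$ has no vertex of degree one. Otherwise, deleting the edge at that vertex would give $|S|-2\le m(v_S-1-r)$, contradicting $m>1$.

Second, no tight $S\subseteq B$ has $e\subseteq V(S)$. It suffices to show that every nonempty $S'\subseteq B-e$ satisfies $|S'|<m|V(S')\setminus e|$. Let $S_g$ be the part of $S'$ in the anti-edge on $g$, and suppose it uses $n_g$ of that anti-edge's new vertices. Then $|S_g|\le mn_g$. This gives the strict inequality if $V(S')\setminus e$ contains any further vertex. If it does not, each nonempty $S_g$ misses a vertex of $g$, because $g\not\subseteq e$. In that case $|S_g|\le1+m(n_g-1)<mn_g$.

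Call an edge *inner* if all its vertices have degree at least two. We glue along an inner edge of $F$ whenever there is one. In that case $I=e$, so by the second fact every term other than $S=\{e\}$ has larger $s$. If $F$ has no inner edge, then by the first fact every term is isomorphic to $F$, has larger $s$, or has an inner edge.

Since $m$ is rational, $s$ takes values in a discrete set. The recursion therefore reaches $s\ge2(a+r+1)$ after a bounded number of steps, and (11) follows by backward induction. ∎

## 6 Planting (Proposition 9)

We put a Gibbs measure on the valid lists that strongly favours short lists. If it still gives weight to many jobs, then planting changes it substantially. Lemma 12 converts this into a lower bound on $\mathcal D$, and Proposition 8 converts that into decay.

*Proof of Proposition 9.* There are $n^{O(1)}$ possible jobs, and valid lists have length at most $n^r$. For a large constant $\kappa$, define
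$$
Q(G):=n^{-\kappa n^r}+\sum_{\xi\text{ valid for }G}n^{-\kappa|\xi|},\qquad u:=\log Q,
$$
$$
w_\xi(G):=\mathbf 1_{\{\xi\text{ valid for }G\}}\frac{n^{-\kappa|\xi|}}{Q(G)},\qquad t(G):=\sum_\xi|\xi|\,w_\xi(G).
$$
By (P1), $u$ is $H$-increasing. Also $\|u\|\le\kappa n^r\log n$. The terms of $Q$ other than that of the empty list sum to at most $n^{-a}$. Hence $u\le n^{-a}$ always, and $u\le-1$ if the empty list is not valid. Writing $\Psi(p):=-\mathbb E_{\pi_p}u$, we obtain
$$
\pi_p(\text{the empty list is not valid})\le\Psi(p)+n^{-a}. \tag{12}
$$

If some list is valid for $G$, then $\sum_\xi w_\xi(G)\ge1/2$. Comparing with a shortest valid list gives $-u(G)\le2\kappa t(G)\log n$. For $p\in[q,2q]$, Proposition 8 shows that no list is valid with probability at most $\varepsilon+n^{-a}$. Thus
$$
\Psi(p)\le2\kappa\log n\cdot\mathbb E_\pi t+(\varepsilon+n^{-a})\|u\|. \tag{13}
$$

For a copy $T$ of $H$ that is edge-disjoint from $G$, property (P1) implies
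$$
\sum_\xi|\nabla_Tw_\xi(G)|\le2\Bigl(1-\frac{Q(G)}{Q(G\cup T)}\Bigr)\le2\min\{1,\nabla_Tu(G)\}.
$$
It follows that
$$
\sum_\xi\mathcal D(w_\xi)\le2\mathcal D(u),\qquad\sum_\xi\mathcal E(w_\xi)\le n^{-\omega(1)}. \tag{14}
$$

For each $\xi$, apply Lemma 12(ii) to the set of typical $G$ for which $\xi$ is valid. This is allowed by (P3). Call an admissible placement of $J\in\xi$ *successful* if $\xi-J$ is valid for $G^+:=G\cup\varphi(X)$. By (P2), an $\Omega(1)$ proportion of all placements are successful. For these,
$$
w_\xi(G)\le|\nabla_{\varphi(X)}w_\xi(G)|+w_\xi(G^+)\le|\nabla_{\varphi(X)}w_\xi(G)|+n^{-\kappa}w_{\xi-J}(G^+).
$$
Multiply by $\pi(G)$ and by the indicator of success, average over $\varphi$, and sum over $\xi$, $G$ and $J\in\xi$. We estimate the three resulting sums.

* The left-hand side gives at least $\Omega(\mathbb E_\pi t)-n^{-\omega(1)}$, by Lemma 6.
* The first term on the right gives at most $O(n^rp(\log n)^{-4})\mathcal D(u)+n^{-\omega(1)}$, by Lemma 12(ii) and (14).
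* For the last term, fix $J$ and $\varphi$. We have $\sum_{\xi\ni J}w_{\xi-J}\le1$ and $\pi(G)\le p^{-|X|}\pi(G^+)$, and $J$ has multiplicity at most $n^r$ in $\xi$. The total is therefore $n^{O(1)-\kappa}$, where the implicit constant does not depend on $\kappa$. This is at most $n^{-a}$ for large $\kappa$.

We conclude that
$$
\mathbb E_\pi t\le O\bigl(n^rp(\log n)^{-4}\bigr)\mathcal D(u)+O(n^{-a}).
$$
Combining this with (13) and Proposition 8 yields, for some $c'>0$ and all $p\in[q,2q]$,
$$
\Psi'(p)\le-\frac{c'(\log n)^3}{p}\Bigl(\Psi(p)-n^{r+1}(\varepsilon+n^{-a})\Bigr).
$$
Hence
$$\Psi(2q)\le n^{r+1}(\varepsilon+n^{-a})+2^{-c'(\log n)^3}\|u\|,$$
and (12) completes the proof. ∎

## 7 Packings without conditioning (Theorems 2 and 3)

For the existence statements, we condition on the class $\rho$ and verify the hypothesis of Theorem 7 for a suitable $\ell$.

*Proof of Theorem 3.* (i) In a finite abelian group $\Gamma$ of exponent at most $k$, every sequence of at least $k(1+\log|\Gamma|)$ elements has a nonempty subsequence with sum zero [2, Theorem 1.1]. So a maximal divisible subgraph of any $G$ misses only $O(\log|\Gamma|)=O(n^j)$ edges, and Theorem 7 applies.

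(ii) Let $S\subseteq H$ attain $m=m_r(H)$. The size of an $H$-packing is at most the number of copies of $S$. This number has expectation at most
$$n^rp\,(n^{1/m}p)^{|S|-1}=o(n^rp).$$
Since $\mathbb G_{n,p}$ whp has $\Theta(n^rp)$ edges, Markov's inequality gives the claim. ∎

*Proof of Theorem 2.* Let $\rho_x\in\{0,\dots,d-1\}$ be the residue of $\deg(x)$ modulo $d$. Let $\ell$ be the least integer with
$$2\ell\ge\sum_x\rho_x\qquad\text{and}\qquad \ell\equiv|G|\pmod h.$$
Then $\ell$ depends only on $\rho$, every leave has at least $\ell$ edges, and $(|G|-\ell)/h$ is the expression in the theorem. By Theorem 7 it suffices to find, under $\pi_{p_0}$, a subgraph of class $\rho$ with $\ell$ edges. If $d=1$, then $\ell<h$ and any $\ell$ edges will do. So assume $d\ge2$.

The class is asymptotically uniform on $\Gamma$, which projects onto the degree residues of any $n-1$ vertices. We may therefore assume that each residue occurs at least $n/(2d)$ times. Since $d$ divides $2h$, the number $(2\ell-\sum_x\rho_x)/d$ is a bounded nonnegative integer. Set $t_x:=d$ for that many vertices with $\rho_x=0$, and $t_x:=\rho_x$ for all others. Any subgraph with degrees $(t_x)$ has $\ell$ edges and class $\rho$.

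As many vertices have $t_x=1$, we can split the vertices into two parts, each with $t$-sum $\ell$. List each part, writing $x$ in $t_x$ consecutive positions. For $1\le i\le d$, let $U_i$ and $U_i'$ be the sets of vertices in positions congruent to $i$ modulo $d$ in the two lists. Then $|U_i|=|U_i'|=\Omega(n)$, and it suffices to find edge-disjoint perfect matchings between $U_i$ and $U_i'$ for all $i$.

Colour the edges of $\mathbb G_{n,p_0}$ independently and uniformly with colours $0,\dots,d$. Let $\mathcal B$ be the event that, for some $i\ge1$, colour $i$ contains no perfect matching between $U_i$ and $U_i'$. The standard union bound over violations of Hall's condition gives $\mathbb P(\mathcal B)\le e^{-\Omega(np_0)}$.

Given the edges of nonzero colour, all other pairs are present independently with probability $\Theta(p_0)$. Averaging over the edges of nonzero colour, we get
$$\bigl|\mathbb E[\mathbf 1_{\mathcal B}\,\gamma([G])]\bigr|\le e^{-\Omega(p_0|\gamma|)}$$
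for every character $\gamma$. By (2) and Lemma 4, $\mathcal B$ has probability $\exp(-n^{\Omega(1)})$ also after conditioning on the class. ∎

## 8 Concluding remarks

Our argument uses no earlier existence theorem for designs, so it also reproves that a large divisible complete $r$-graph has an $H$-decomposition [8, 13, 21]. To see this, apply Theorem 7 with $m=\max\{2,m_r(H)\}$, $p=1/2$, $\rho=0$ and $\ell=0$. The measure $\pi$ is then invariant under complementation, so some $G$ and its complement are both decomposable.

We have not determined the correct power of $\log n$ in (1). For triangles some power is needed in Theorem 2, since otherwise too many edges lie in no triangle. The cautionary examples in [18] suggest that the answer for general $H$ may be delicate.

**Problem 1.** For every graph $H$ containing a cycle, determine up to a constant factor the least $p$ from which on the conclusion of Theorem 2 holds.

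The proof also gives no efficient way to find the decompositions, and it would be interesting to have a polynomial-time algorithm in the whole range (1).

## References

[1] S. Agrawal, Y. Ding, A. Saberi and Y. Ye. Price of correlations in stochastic optimization. *Oper. Res.* 60 (2012).

[2] W. R. Alford, A. Granville and C. Pomerance. There are infinitely many Carmichael numbers. *Ann. of Math.* 139 (1994).

[3] Y. Caro and R. Yuster. Packing graphs: the packing problem solved. *Electron. J. Combin.* 4 (1997).

[4] F. Chung, R. Graham, P. Frankl and J. Shearer. Some intersection theorems for ordered sets and graphs. *J. Combin. Theory Ser. A* 43 (1986).

[5] M. Delcourt, T. Kelly and L. Postle. Clique decompositions in random graphs via refined absorption. arXiv:2402.17857.

[6] M. Delcourt and L. Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855.

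[7] P. Diaconis and L. Saloff-Coste. Comparison theorems for reversible Markov chains. *Ann. Appl. Probab.* 3 (1993).

[8] S. Glock, D. Kühn, A. Lo and D. Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. *Mem. Amer. Math. Soc.* 284 (2023).

[9] J. Graver and W. Jurkat. The module structure of integral designs. *J. Combin. Theory Ser. A* 15 (1973).

[10] A. Johansson, J. Kahn and V. Vu. Factors in random graphs. *Random Structures Algorithms* 33 (2008).

[11] F. Joos and Z. Smith. Fractional clique decompositions in random hypergraphs. arXiv:2609.29943.

[12] D. Karger. Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. *Proc. SODA* (1993).

[13] P. Keevash. The existence of designs. arXiv:1401.3665.

[14] P. Keevash. The existence of designs II. arXiv:1802.05900.

[15] S. Khanna, A. Putterman and M. Sudan. Code sparsification and its applications. *Proc. SODA* (2024).

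[16] J. H. Kim and V. Vu. Concentration of multivariate polynomials and its applications. *Combinatorica* 20 (2000).

[17] G. Mahabaduge and M. Simkin. On fractional triangle decompositions of random graphs. arXiv:2511.15877.

[18] M. Šileikis and L. Warnke. Counting extensions revisited. arXiv:1911.03012.

[19] J. Spencer. Counting extensions. *J. Combin. Theory Ser. A* 55 (1990).

[20] T. Tran. The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling. arXiv:2610.00924.

[21] R. M. Wilson. Decompositions of complete graphs into subgraphs isomorphic to a given graph. *Proc. Fifth British Combinatorial Conference* (1976).

[22] R. M. Wilson. Signed hypergraph designs and diagonal forms for some incidence matrices. *Des. Codes Cryptogr.* 17 (1999).

[23] R. Yuster. Combinatorial and computational aspects of graph packing and graph decomposition. *Comput. Sci. Rev.* 1 (2007).

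## Appendix A: Proofs of Lemmas 4 and 6

The proof of Lemma 4 adapts Karger's contraction argument [12], which was extended to codes in [15].

*Proof of Lemma 4.* Regard each character as the vector $(\gamma([f]))_f$. The character group is invariant under permutations of $[n]$, which act transitively on the $N:=\binom nr$ coordinates. By Shearer's entropy inequality [4], its projection to any $N'$ coordinates has size at least $|\Gamma|^{N'/N}$.

Apply this to the coordinates outside the support of a subgroup $\Lambda$, where the projection has size at most $|\Gamma|/|\Lambda|$. It follows that the support of $\Lambda$ has size at least $\tau\log_2|\Lambda|$, where
$$\tau:=N/\log_2|\Gamma|=\Omega(n).$$
In particular, $|\gamma|\ge\tau$ for every $\gamma\ne1$.

Fix $w\ge\tau$ and put $\alpha:=w/\tau$. Start with the whole character group. While the current group $\Lambda$ has $\log_2|\Lambda|>2\alpha$, choose a uniformly random coordinate in its support and pass to the subgroup that is trivial there.

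Each step lowers $\log_2|\Lambda|$ by at least one. A character with $|\gamma|\le w$ survives the step with probability at least $1-\alpha/\log_2|\Lambda|$. By induction, it survives to the end with probability at least
$$
\prod_{0\le i\le\log_2|\Gamma|}\Bigl(1-\frac{\alpha}{2\alpha+i}\Bigr)\ge n^{-O(\alpha)}.
$$
At most $4^\alpha$ characters survive. So at most $\exp(O(w\log n/n))$ characters have $|\gamma|\le w$. Summing over $w\ge\tau$ and using $np\ge n^{1-1/m}$ gives the lemma. ∎

*Proof of Lemma 6.* We use the Kim–Vu inequality [16]. Let $P$ be a multilinear polynomial of degree $D$, with nonnegative coefficients, in $N$ independent indicators. Let $E'$ be the largest expectation of a partial derivative of positive order, and suppose $E'\le\mathbb EP$. Then, for $\lambda>1$,
$$
\mathbb P\bigl(|P-\mathbb EP|>O_D(\lambda^D)\sqrt{E'\,\mathbb EP}\bigr)=O(N^{D-1}e^{-\lambda}).
$$

Let $P$ be one of the counts in (T1), evaluated in $\mathbb G_{n,p}$. Its mean is $(1-O(1/n))n^{|U\setminus R|}p^{|X|}$. Sparseness gives $n^{|V(S)\setminus R|}p^{|S|}\ge(\log n)^{C_0}$ for every nonempty $S\subseteq X$, so $E'=O(\mathbb EP/(\log n)^{C_0})$. Take $\lambda=(\log n)^3$ and $C_0$ large. Then $Y:=2(P-\mathbb EP)/(\delta\,\mathbb EP)$ satisfies
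$$\mathbb P(|Y|>1/2)\le e^{-(\log n)^3/2}.$$
The counts in (T2) are binomial, and obey the same estimate by the Chernoff bound.

In both cases $Y$ is a polynomial of bounded degree whose coefficients have absolute sum $n^{O(1)}$. For $s:=\lceil(\log n)^{3/2}\rceil$ this gives $\mathbb EY^{2s}\le2\cdot4^{-s}$. Applying (3) to each monomial yields $\mathbb E_\pi Y^{2s}\le3\cdot4^{-s}$. Hence $\pi(|Y|>1)=n^{-\omega(1)}$, and a union bound over the $n^{O(1)}$ counts completes the proof. ∎

## Appendix B: Proof of Lemma 5

Given $2j$ distinct vertices $x_1^0,x_1^1,\dots,x_j^0,x_j^1$, the associated *octahedron* is the vector
$$\sum_{\epsilon\in\{0,1\}^j}(-1)^{\epsilon_1+\dots+\epsilon_j}\{x_1^{\epsilon_1},\dots,x_j^{\epsilon_j}\}.$$
We use the following theorem of Graver and Jurkat [9]. If $|W|\ge2j$, then octahedra generate all integer vectors on the $j$-subsets of $W$ in which every set of size less than $j$ has degree zero.

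*Proof of Lemma 5.* Let $I$ be maximal under inclusion among the traces $f\cap R$ with $M(f)\ne0$, and put $i:=|I|$. For $j=0,\dots,r-i$ in turn, we subtract copies of $H$ that meet $R$ exactly in $I$, so as to make $\deg_M(I\cup J)=0$ for all $j$-sets $J\subseteq W$.

Suppose this has been done for all smaller sizes, and let $z(J):=\deg_M(I\cup J)$. For $J'\subseteq W$ with $|J'|<j$, the maximality of $I$ makes $\deg_z(J')$ a multiple of $\deg_M(I\cup J')=0$. Since $M$ is divisible, $z/d_{i+j}$ is therefore an integer combination of octahedra.

Fix an octahedron and an $(i+j)$-set $S\subseteq V(H)$. Embed $H$ so that $S$ maps onto $I\cup\{x_1^0,\dots,x_j^0\}$ and all other vertices map into $W$, away from the octahedron. Take the alternating sum of the $2^j$ copies obtained by replacing some of the $x_l^0$ by $x_l^1$. In this sum, the sets $I\cup J$ with $|J|<j$ have degree zero. The degrees of those with $|J|=j$ form $\deg_H(S)$ times the octahedron. As $d_{i+j}$ is the greatest common divisor of the numbers $\deg_H(S)$, we can cancel $z$.

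After the step $j=r-i$, no $r$-set in the support of $M$ contains $I$. The vector is still divisible, and every new trace is a proper subset of $I$. The down-closure of the set of traces has therefore strictly shrunk, and induction completes the proof. ∎
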